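\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\overline{\R^n}}
\newcommand{\cB}{\overline{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Unique continuation for Beltrami systems in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\ge3$, two solutions of a Beltrami system with bounded measurable conformal structures on both source and target are identical if they agree on a set of positive measure, or to infinite order at one point. The proof compares the times that the iterates of a local quasiconformal map take to displace balls of different sizes, and rests on an analogue for flows of Zorich's theorem. As an application, we confirm the conjecture of Hinkkanen and Martin that a non-injective uniformly quasiregular mapping cannot have finite order on a Siegel domain.
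\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A holomorphic function on a plane domain is determined by its Taylor series at any one point. This is why a rational map of degree at least two must turn a Siegel disc through an irrational angle: otherwise some iterate would be the identity.

In higher dimensions, the place of the Cauchy--Riemann equations is taken by the \emph{Beltrami system}
\begin{equation}\label{beltrami}
f'(x)^T H(f(x))\, f'(x) = J_f(x)^{2/n}\, G(x) \quad\text{almost everywhere.}
\end{equation}
Here $G$ and $H$ are \emph{bounded measurable conformal structures} on domains $\Omega,\Omega'\subseteq\R^n$. That is, they are Borel fields of symmetric matrices of determinant one, with eigenvalues in a fixed interval $[1/\beta,\beta]$. A \emph{solution} is a continuous map $f:\Omega\to\Omega'$ in $W^1_{n,\mathrm{loc}}$ that has $J_f\ge0$ and satisfies \eqref{beltrami}. Solutions are $K$-quasiregular with $K=\beta^{2(n-1)}$, and every quasiregular mapping solves such a system. See \cite{IM,Rickman} for the general theory.

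Must two solutions that agree on an open set be identical? They must if $n=2$, because the measurable Riemann mapping theorem makes both structures Euclidean. If $n\ge3$ and $H$ is Euclidean, then the same answer follows from Liouville's theorem \cite{IM}. Unique continuation is also known for sufficiently differentiable structures; see \cite{LL}.

For measurable $G$ and $H$, the closest earlier work is that of Martin \cite{M99,M02}, who proved the Hilbert--Smith conjecture for quasiconformal actions and applied it to this question. An argument of that kind needs a group. One is available when the solutions $f$ and $g$ are homeomorphisms with the same image, but in general $g^{-1}\circ f$ is defined only locally and the domains of its iterates shrink. As far as we know, the general question has remained open.

The same difficulty appears in dynamics. A quasiregular self-map of $\RR=\R^n\cup\{\infty\}$ is \emph{uniformly $K$-quasiregular} if all of its iterates are $K$-quasiregular. A \emph{Siegel domain} of such a map is an invariant Fatou component on which the iterates have a non-constant limit function. Hinkkanen and Martin \cite{HM} showed that the closure of the iterates on a Siegel domain is a compact abelian Lie group (see also \cite{HMM}), and conjectured that this group is infinite.

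We answer both questions, using at branch points an estimate of Fletcher and Nicks \cite{FN}. They bound the distortion of a spherical shell in a way that does not depend on its size. Such a bound survives both iteration and rescaling, and they deduce that orbits at different distances from a superattracting fixed point differ only by a bounded time lag. We make a corresponding comparison of times for maps close to the identity.

\begin{definition}
Let $\Omega\subseteq\R^n$ be open. An injective map $h:\Omega\to\R^n$ is \emph{uniformly $K$-quasiconformal} if each iterate $h^k$ is $K$-quasiconformal on the open set where it is defined. If $\cB(x,2r)\subseteq\Omega$, then the \emph{escape time} of the ball $\cB(x,r)$ is
\[ \tau(x,r)=\inf\{k\in\N : |h^k(y)-y|>\eps r \text{ for some } y\in \cB(x,r)\}\in\N\cup\{\infty\}. \]
Here $\eps=\eps(n)$ is the small constant fixed in Lemma~\ref{lem:newman}.
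\end{definition}

We do not assume that $h(\Omega)\subseteq\Omega$. Escape times of this kind go back to the solution of Hilbert's fifth problem \cite{MZ}.

\subsection{Statement of results}

Throughout the paper, $n\ge3$. Rescaling the iterates of $h$ leads to flows whose orbits may reach infinity in finite time. By a \emph{flow} on $\R^n$ we therefore mean a continuous map $(t,x)\mapsto\phi_t(x)\in\R^n$, defined on an open set $\{T_-(x)<t<T_+(x)\}$ containing $\{0\}\times\R^n$, with the usual properties:
\begin{itemize}
\item $\phi_0$ is the identity;
\item if $\phi_u(x)$ is defined, then $T_\pm(\phi_u(x))=T_\pm(x)-u$ and $\phi_t(\phi_u(x))=\phi_{t+u}(x)$;
\item $\phi_t(x)\to\infty$ as $t$ tends to a finite endpoint $T_\pm(x)$.
\end{itemize}
The flow is \emph{complete} if $T_\pm\equiv\pm\infty$, and \emph{$K$-quasiconformal} if each $\phi_t$ is $K$-quasiconformal on its domain. Everything else depends on the next result, which is an analogue of Zorich's global homeomorphism theorem \cite{Zorich}.

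\begin{theorem}\label{thm:flow}
Let $\phi$ be a $K$-quasiconformal flow on $\R^n$. Then there is a continuous one-parameter group $(\Phi_t)$ of $K$-quasiconformal homeomorphisms of $\RR$ such that $\Phi_t=\phi_t$ wherever $\phi_t$ is defined.
\end{theorem}

This yields the comparison of escape times.

\begin{theorem}\label{thm:times}
There exist $C\ge2$ and $\Lambda\ge10$, depending only on $n$ and $K$, with the following property. If $h:\Omega\to\R^n$ is uniformly $K$-quasiconformal and $B(x,\Lambda r)\subseteq\Omega$, then
\[ \tau(x,r)\le C\,\tau(x',r') \quad\text{whenever } |x'-x|\le r \text{ and } r/2\le r'\le 2r. \]
\end{theorem}

Our main result is strong unique continuation for \eqref{beltrami}, with no regularity assumed of the coefficients.

\begin{theorem}\label{thm:main}
Let $f$ and $g$ be distinct solutions of \eqref{beltrami} on a domain $\Omega$, and let $Z=\{x\in\Omega:f(x)=g(x)\}$. There exist $\delta>0$ and $N$, depending only on $n$ and $\beta$, such that the following hold.
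\begin{enumerate}
\item The Hausdorff dimension of $Z$ is at most $n-\delta$.
\item The set $Z$ does not separate any subdomain of $\Omega$.
\item The difference $f-g$ does not vanish to infinite order at any point. Moreover, if $g$ is locally injective at $x$, then for all small $r$,
\[ \max_{|y-x|\le r}|f(y)-g(y)|\ge r^N. \]
\end{enumerate}
\end{theorem}

\begin{rem}
A rotation can agree with the identity on an $(n-2)$-plane. After a quasiconformal conjugation, this set can have Hausdorff dimension as close to $n$ as we please, so $\delta$ must depend on $\beta$. The bound on the order of contact has no counterpart in the plane, as $z$ and $z+z^m$ show. Theorem~\ref{thm:flow} also fails there, for the flow of $\dot z=z^3$.
\end{rem}

\subsection{Applications to uniformly quasiregular mappings}

Part (ii) of the next theorem is the conjecture of Hinkkanen and Martin.

\begin{theorem}\label{thm:uqr}
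Let $f:\RR\to\RR$ be uniformly $K$-quasiregular, of degree at least two. There exist $\delta>0$ and $N$, depending only on $n$ and $K$, such that the following hold.
\begin{enumerate}
\item The points with finite forward orbit form a set of Hausdorff dimension at most $n-\delta$.
\item If $U$ is a Siegel domain of $f$, then $f|_U$ has infinite order.
\item If $k\in\N$ and $f^k(x)=x\in\R^n$, then $\max_{|y-x|\le r}|f^k(y)-y|\ge r^N$ for all small $r$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

We write $\chi$ for the chordal metric and $\vol$ for spherical volume. A continuous map $f\in W^1_{n,\mathrm{loc}}$ is \emph{$K$-quasiregular} if $|f'(x)|^n/K\le J_f(x)\le K\min_{|e|=1}|f'(x)e|^n$ almost everywhere, and \emph{$K$-quasiconformal} if it is also injective. A non-constant quasiregular map is discrete and open, and maps null sets to null sets. Its branch set $B_f$, where the local index $i(x,f)$ exceeds one, is closed and has topological dimension at most $n-2$ \cite{Rickman}. A closed set of such dimension separates no domain. This applies in particular to arcs, because $n\ge3$.

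We use the following facts from \cite[\S\S17--21, 37]{Vaisala} freely. A locally uniform limit of $K$-quasiconformal maps of a domain is constant or $K$-quasiconformal. A family of such maps is normal if it is locally bounded, or if the images of three given points stay chordally apart. A $K$-quasiconformal map $\R^n\to\RR$ extends to a $K$-quasiconformal homeomorphism of $\RR$.

Let $l(x,f,r)$ and $L(x,f,r)$ be the minimum and maximum of $|f(y)-f(x)|$ over $|y-x|=r$. We need the following part of the shell estimate of Fletcher and Nicks.

\begin{theorem}[{\cite[Theorem 1.1]{FN}}]\label{thm:FN}
Let $f$ be quasiregular and non-constant near $x$. There are positive constants $C_0,r_0,\mu,\nu$ such that, for $0<T\le1$ and $0<r<r_0$,
\[ T^{-\mu}\le \frac{L(x,f,r)}{l(x,f,Tr)}\le C_0T^{-\nu}. \]
\end{theorem}

For injective maps the estimate is classical, and its range of validity is uniform.

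\begin{lemma}\label{lem:shell}
Let $\alpha=K^{1/(1-n)}$. There is $A=A(n,K)$ such that, if $g:B(x,2r)\to\R^n$ is $K$-quasiconformal and $0<T\le1$, then
\begin{equation}\label{shell}
A^{-1}T^{1/\alpha}L(x,g,r)\le l(x,g,Tr)\le L(x,g,Tr)\le AT^{\alpha}\,l(x,g,r)
\end{equation}
and
\begin{equation}\label{volume}
\diam_\chi g(B(x,r))\le A\,\bigl(\vol g(B(x,2r))\bigr)^{1/n}.
\end{equation}
\end{lemma}

\begin{proof}
Comparing the moduli of the paths that cross the shell $Tr<|y-x|<r$ and its image gives $L(x,g,r)\ge T^{-\alpha}l(x,g,Tr)$ and $l(x,g,r)\le T^{-1/\alpha}L(x,g,Tr)$. At radii up to $r$, the ratio $L/l$ is bounded by local quasisymmetry \cite[Theorem 11.14]{Heinonen}. This proves \eqref{shell}.

Let $v$ be the volume in \eqref{volume}, which we may assume is small. The spherical $n$-energy of $g$ is at most $Kv$. By the Sobolev inequality on spheres, there is $\rho\in(r,2r)$ such that $g(\partial B(x,\rho))$ lies in a cap of diameter $O(v^{1/n})$. The complement of this cap is connected and too large to lie in $g(B(x,\rho))$, so it is disjoint from that set.
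\end{proof}

We quote three results on transformation groups.
\begin{itemize}
\item A locally compact group acting effectively on a Riemannian manifold by quasiconformal homeomorphisms is a Lie group (Martin \cite{M99,M02}).
\item There is $\eps=\eps(n)\in(0,1/10)$ such that a periodic homeomorphism of $\RR$ is the identity if none of its iterates moves a point of $\cB(0,1)$ by more than $2\eps$ (Newman's theorem; see \cite{Newman,Dress}).
\item A non-trivial continuous action of a torus on a sphere has only finitely many isotropy groups (Floyd \cite{Floyd}). It also has a one-dimensional orbit, since Borel's formula \cite[Chapter XIII]{Borel} provides a subtorus of codimension one whose fixed set is larger than that of the whole torus.
\end{itemize}

\begin{lemma}\label{lem:newman}
With $\eps$ as above, there is an integer $C=C(n,K)\ge2$ such that the following hold for every uniformly $K$-quasiconformal homeomorphism $g$ of $\RR$.
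\begin{enumerate}
\item If $|g^k(y)-y|\le2\eps$ for $|y|\le1$ and all $k\in\N$, then $g$ is the identity.
\item If $|g^k(y)-y|\le\eps$ for $|y|\le1$ and $1\le k\le C$, then $|g(y)-y|\le\eps/4$ for $|y|\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the closure of the iterates is a compact semigroup of homeomorphisms, and hence a compact group. It is a Lie group by Martin's theorem and is torsion-free by Newman's theorem, so it is trivial. If (ii) failed for every $C$, then a subsequence of counterexamples would converge uniformly to a map contradicting (i).
\end{proof}

A \emph{$b$-arc} is a compact arc in $\R^n$ in which the diameter of every subarc is at most $b$ times the distance between its endpoints. It has a quasisymmetric parametrization by $[0,1]$, with control depending only on $n$ and $b$ \cite[Theorem 4.9]{TV}. By the Arzel\`a--Ascoli theorem applied to subarcs, it follows that
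\begin{equation}\label{arclimit}
\text{each bounded part of a local Hausdorff limit of $b$-arcs lies in a $b$-arc.}
\end{equation}
The next lemma is essentially known; the compactness argument follows V\"ais\"al\"a \cite{V88}.

\begin{lemma}\label{lem:arcs}
Let $\gamma$ be a $b$-arc.
\begin{enumerate}
\item Every ball $B(x,r)$ contains a point at distance at least $\delta_0r$ from $\gamma$, where $\delta_0=\delta_0(n,b)>0$.
\item Two points of $B(x,r)$ at distance at least $\delta r$ from $\gamma$ can be joined in $B(x,2r)$ by a path at distance at least $\delta'r$ from $\gamma$, where $\delta'=\delta'(n,b,\delta)>0$.
\item If $U\subseteq\R^n$ is a domain, then every $K$-quasiconformal map $g:U\setminus\gamma\to\RR$ extends to a $K$-quasiconformal map of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) or (ii) failed, then rescaling and \eqref{arclimit} would give a closed subset of an arc that has interior or separates a ball. Neither is possible.

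By (i), $\gamma$ is a null set. Given $x,y\notin\gamma$, choose points as in (i) in the balls of radius $2^{-k}|x-y|$ about $x$ and about $y$, for $k\ge0$. Join consecutive points, and the two points with $k=0$, by paths as in (ii). These can be taken to have length comparable to the radii. The resulting curve shows that $\R^n\setminus\gamma$ is a uniform domain. By Jones's extension theorem \cite{Jones}, every function in $W^1_n(\R^n\setminus\gamma)$ therefore belongs to $W^1_n(\R^n)$.

After composition with a M\"obius map, $g$ is bounded near a given point of $\gamma\cap U$. Being injective, it has finite $n$-energy there. Using a cut-off function, we see that $g\in W^1_{n,\mathrm{loc}}$ across $\gamma$. It satisfies the distortion inequalities, so it has a continuous, $K$-quasiregular representative \cite[Chapter VII]{Rickman}. This extension is open, is injective off $\gamma$, and maps $\gamma\cap U$ to a null set. Hence it is injective.
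\end{proof}

\section{Local behaviour of quasiconformal flows}

The aim of this section is to show that short pieces of orbits are $b$-arcs. For a flow $\phi$, we define $\tau(x,r)=\tau_\phi(x,r)$ as the infimum of the times $t>0$ at which $\phi_t$ moves some point of $\cB(x,r)$ by more than $\eps r$. We show first that a rotation cannot slow down at a power rate.

\begin{lemma}\label{lem:rotation}
Let $\lambda>1$ and let $\F$ be the set of non-trivial complete $K$-quasiconformal flows $\xi$ on $\R^n$ such that
\begin{equation}\label{bounded}
|\xi_t(y)|\le\lambda\max\{1,|y|\}\quad\text{for all $t$ and $y$.}
\end{equation}
Then $\inf_{m\in\N}2^{-m}\tau_\xi(0,\lambda^m)=0$ for every $\xi\in\F$.
\end{lemma}

\begin{proof}
The $K$-quasiconformal homeomorphisms that, together with their inverses, obey the bound \eqref{bounded} form a compact set. So for $\xi\in\F$ the closure of $\{\xi_t\}$ is a compact connected abelian group, which is a torus by Martin's theorem. A one-dimensional orbit of this torus is a non-constant periodic orbit of $\xi$, and the period of any periodic orbit is determined by its isotropy group. Hence there is a least period $P(\xi)\in(0,\infty)$ among the non-constant periodic orbits. Give $\F$ the topology of locally uniform convergence on $\R\times\R^n$. The function $P$ is Borel, since $\{P\le c\}$ is the union over $k$ of the closed sets of flows having an orbit that meets $\cB(0,k)$, has diameter at least $1/k$ and closes up at a time in $[1/k,c]$.

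Next we normalize time. Put
\[ \Delta(t)=\max_{0\le u\le t,\ |y|\le1}|\xi_u(y)-y|,\qquad w(\xi)=\int_0^\infty\max\{0,1-\Delta(t)/\eps\}\,dt. \]
By Lemma~\ref{lem:newman}(i), $\Delta(t)>2\eps$ for large $t$, so $w$ is finite and continuous on $\F$. By Lemma~\ref{lem:newman}(ii),
\begin{equation}\label{w}
\tau_\xi(0,1)/(2C)\le w(\xi)\le\tau_\xi(0,1).
\end{equation}
The set $\F_1=\{w=1\}$ is compact. Indeed, if $\xi^j\in\F_1$ and $t_j\to0^+$, then every limit of $\xi^j_{t_j}$ is the identity, by \eqref{w} and Lemma~\ref{lem:newman}(i). This gives equicontinuity in time, and \eqref{w} shows that limit flows are non-trivial.

Let $(\mathcal R\xi)_t(y)=\xi_t(\lambda y)/\lambda$, so that $\mathcal R$ maps $\F$ to itself. For $\xi\in\F_1$, let $a(\xi)=w(\mathcal R\xi)$ and $(\mathcal S\xi)_t=(\mathcal R\xi)_{a(\xi)t}$. Then $a:\F_1\to(0,\infty)$ and $\mathcal S:\F_1\to\F_1$ are continuous, and
\begin{equation}\label{cocycle}
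\prod_{i=0}^{m-1}a(\mathcal S^i\xi)=w(\mathcal R^m\xi)=\frac{P(\xi)}{P(\mathcal S^m\xi)}.
\end{equation}

Suppose that the lemma fails for some $\xi$, which we may take in $\F_1$. By \eqref{w}, the product in \eqref{cocycle} is at least a constant times $2^m$. A weak limit of the averages of the point masses at $\xi,\dots,\mathcal S^{m-1}\xi$ is then an $\mathcal S$-invariant probability measure for which $\log a$ has positive integral. By Birkhoff's theorem and \eqref{cocycle}, $P\circ\mathcal S^m\to0$ on a set of positive measure. This contradicts Poincar\'e recurrence for the sets $\{P\ge1/k\}$.
\end{proof}

Part (i) of the next lemma is similar to the Lipschitz estimate at fixed points in \cite{HMM}.

\begin{lemma}\label{lem:orbits}
Let $\phi$ be a $K$-quasiconformal flow and let $p_0$ be neither fixed nor periodic. There are positive constants $\rho,t_0,b$ and $A_1=A_1(n,K)$ such that $\phi_t$ is defined on $\cB(p_0,5\rho)$ for $|t|\le t_0$, and the following hold for $x\in V=\cB(p_0,\rho)$.
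\begin{enumerate}
\item If $|t|\le t_0$ and $|\phi_t(x)-x|\le r\le\rho$, then $r/A_1\le l(x,\phi_t,r)\le L(x,\phi_t,r)\le A_1r$.
\item If $0<t\le t_0$, then $0<\diam\{\phi_u(x):0\le u\le t\}\le b\,|\phi_t(x)-x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_0<\min\{T_+(p_0),-T_-(p_0)\}$. For small $\rho$, the maps $\phi_t$ with $0<|t|\le t_0$ are defined and have no fixed points on $\cB(p_0,5\rho)$. Otherwise, points tending to $p_0$ would be fixed at times in $[t_0/2,t_0]$, and so would $p_0$.

In (i) we may assume that $t\ne0$. If $L(x,\phi_t,2r)\le r$, then $\phi_t$ maps $\cB(x,2r)$ into itself. If $l(x,\phi_t,r)\ge2r$, then $\phi_t^{-1}$ maps $\cB(x,r)$ into itself. Brouwer's theorem excludes both cases, and (i) follows from \eqref{shell}.

Choose $r_0\in(0,\rho]$ with $r_0\le|\phi_{t_0}(x)-x|$ on $V$. For $x\in V$ and $r\le r_0$, let $\sigma(x,r)$ be the first positive time at which $|\phi_t(x)-x|=r$. Then $\tau\le\sigma\le t_0$. Put $\lambda=A_1+2$. If $0\le t,u\le\sigma(x,r)$, then $|\phi_t(\phi_u(x))-x|\le(A_1+1)r$ by (i). Hence
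\begin{equation}\label{sigma}
\sigma(x,\lambda r)\ge2\sigma(x,r)\quad\text{when }\lambda r\le r_0.
\end{equation}

We shall twice rescale the flow. Let $x_j\in V$ and $r_j\to0$, let $u_j>0$ be such that $u_j/\tau(x_j,r_j)$ is bounded, and put
\begin{equation}\label{blowup}
\phi^j_t(y)=\bigl(\phi_{u_jt}(x_j+r_jy)-x_j\bigr)/r_j.
\end{equation}
For bounded $t_j\ge0$, \eqref{sigma} provides $m$ such that $u_jt_j\le\sigma(x_j,\lambda^mr_j)$ for large $j$. By (i), a subsequence of $\phi^j_{t_j}$ then converges to a $K$-quasiconformal homeomorphism of $\R^n$. If $t_j\to0$, then the limit is the identity by Lemma~\ref{lem:newman}(i). So a subsequence of $\phi^j$ converges, locally uniformly on $[0,\infty)\times\R^n$, to a complete $K$-quasiconformal flow $\xi$.

We claim that $Q=\sigma/\tau$ is bounded on $V\times(0,r_0]$. It is bounded on each $V\times[r,r_0]$. So if the claim fails, we can choose $x_j$ and $r_j\to0$ such that $Q(x_j,r_j)\to\infty$ and $Q(x_j,r)\le2Q(x_j,r_j)$ for $r_j\le r\le r_0$. Take $u_j=\tau(x_j,r_j)$ in \eqref{blowup}. The limit $\xi$ is non-trivial, and $|\xi_t(0)|\le1$ for $t\ge0$. By (i), the maps $\xi_t$ with $t\ge0$ satisfy \eqref{bounded}, and their closure is a compact semigroup of homeomorphisms. This is a group, so \eqref{bounded} holds for all $t$. However, \eqref{sigma} gives
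\[ \tau(x_j,\lambda^mr_j)\ge\frac{2^m\sigma(x_j,r_j)}{2Q(x_j,r_j)}=2^{m-1}u_j \]
for large $j$. Thus $\tau_\xi(0,\lambda^m)\ge2^{m-1}$ for all $m$, contrary to Lemma~\ref{lem:rotation}. The claim follows; say $Q\le Q_0$.

Finally, suppose that (ii) fails for every $b$. Then there are $x_j\in V$ and $t_j\in(0,t_0]$ with $|\phi_{t_j}(x_j)-x_j|=o(r_j)$, where $r_j=2\max_{0\le u\le t_j}|\phi_u(x_j)-x_j|$. The absence of fixed points forces $t_j\to0$, and so $r_j\to0$. We have
\[ \tau(x_j,r_j)\le t_j\le\sigma(x_j,r_j)\le Q_0\,\tau(x_j,r_j), \]
so we may take $u_j=t_j$ in \eqref{blowup}. The limit has $\xi_1(0)=0$, and hence $|\xi_t(0)|\le1/2$ for all $t$. Therefore $\sigma(x_j,r_j)/t_j\to\infty$, which contradicts the last display.
\end{proof}

\section{Extension of flows to the sphere}

Fix $\omega\in(0,1/2)$ with $A\omega^\alpha\le1/20$. The next lemma says that a M\"obius invariant form of the shell estimate persists when a thin tube is removed from the domain.

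\begin{lemma}\label{lem:neck}
There is $\theta=\theta(n,K,b)\in(0,1/2)$ with the following property. Let $\gamma$ be a $b$-arc, let $|q-p|=r>0$, and let $g$ be $K$-quasiconformal on
\[ B(q,r)\cup\{y\in B(p,r/\theta):\dist(y,\gamma)>\theta r\}. \]
Put $q_i=p+\omega^i(q-p)$ and $d_i=\chi(g(q_i),g(q_{i+1}))$. Then $\min\{d_0,d_2\}\le d_1/2$.
\end{lemma}

\begin{proof}
Take counterexamples $g_j,\gamma_j$ with $\theta_j\to0$, normalized so that $p=0$ and $q=e_1$. We may assume that $\gamma_j$ converges to a closed set $X$, possibly empty. By \eqref{arclimit}, $\R^n\setminus X$ is connected and dense. After composition with M\"obius maps, a subsequence of $g_j$ converges on $B(e_1,1)\cup(\R^n\setminus X)$ to a $K$-quasiconformal map $g$. By \eqref{arclimit} and Lemma~\ref{lem:arcs}(iii), $g$ extends to $\R^n$, and hence to $\RR$.

We may arrange that $g$ fixes $0$ and $\infty$. By \eqref{shell}, the points $y_i=g(q_i)$ satisfy $|y_{i+1}|\le|y_i|/20$, and so
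\[ \frac{|y_0-y_1|\,|y_2-y_3|}{|y_0-y_2|\,|y_1-y_3|}<\frac19. \]
Cross-ratios are M\"obius invariant and can be computed chordally. For $g_j$ with $j$ large we therefore get $9d_0d_2<(d_0+d_1)(d_1+d_2)$. This is impossible if $d_0$ and $d_2$ both exceed $d_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
If $T_+\equiv\infty$, then each $\phi_t$ is a homeomorphism of $\R^n$ and we let it fix $\infty$. So suppose that $s=T_+(p_0)<\infty$ for some $p_0$. Let $D=\{T_+>s\}$ and $E=\R^n\setminus D$. The set $D$ is open, and $\phi_t$ is $K$-quasiconformal on it for $0\le t\le s$. Also $p_0\in\partial D$, since $\phi_{-t}(p_0)\in D$ for small $t>0$. The main task is to show that, near $p_0$, the set $E$ lies on a single orbit.

Apply Lemma~\ref{lem:orbits} at $p_0$. Choose $t_1\le t_0/2$ and an open ball $U$ about $p_0$, of radius at most $\rho/2$, such that
\[ O(p)=\{\phi_t(p):|t|\le t_1\}\subseteq V\quad\text{for all } p\in U. \]
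Each $O(p)$ is a $b$-arc. After shrinking $U$, we also have
\begin{equation}\label{return}
y\in U,\quad \phi_u(y)\in U,\quad |u|\le s\quad\Longrightarrow\quad|u|\le t_1.
\end{equation}
For otherwise there are $y_j\to p_0$ and $u_j\to u\in[t_1,s]$ with $\phi_{u_j}(y_j)\to p_0$. Applying $\phi_{-t_1}$ gives $\phi_{u-t_1}(p_0)=\phi_{-t_1}(p_0)$, whereas $p_0$ is not periodic. For a ball $B\subseteq U$, define the open set
\[ W(B)=\bigcup_{0\le t\le s}\phi_t(B\cap D). \]

\emph{Step 1. Given $\delta>0$, the following holds for all sufficiently small $\kappa>0$. If $B(p',\kappa r)\subseteq B(p,r)\subseteq U$ and $\dist(p',O(p))\ge\delta r$, then $W(B(p,\kappa r))$ and $W(B(p',\kappa r))$ are disjoint.}

If they meet, then \eqref{return} gives $y\in B(p,\kappa r)$ and $|u|\le t_1$ with $\phi_u(y)\in B(p',\kappa r)$. Since $|\phi_u(y)-y|\le2r$, Lemma~\ref{lem:orbits}(i) and \eqref{shell} yield $|\phi_u(p)-\phi_u(y)|\le2AA_1\kappa^\alpha r$. Thus $\delta\le\kappa+2AA_1\kappa^\alpha$, which fails for small $\kappa$.

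\medskip
Take $\theta$ from Lemma~\ref{lem:neck}. We call $(p,q)$ a \emph{contact of radius} $r=|q-p|>0$ if
\[ p\in E,\qquad B(q,r)\subseteq D,\qquad B(p,3r/\theta)\subseteq U. \]
Given a parameter $R>0$, put
\[ v(p,q)=\vol\bigl(R^{-1}W(B(p,3r/\theta))\bigr),\qquad d(y,y')=\max_{0\le t\le s}\chi\bigl(\phi_t(y)/R,\,\phi_t(y')/R\bigr) \]
for $y,y'\in D$. In Steps 2 and 3, constants depend only on $n$, $K$ and $b$. In particular they do not depend on $R$.

\medskip
\emph{Step 2. For every contact $(p,q)$, there are points $y_k\in D$ converging to a point of $E$ such that $d(q,y_k)\le A_2\,v(p,q)^{1/n}$.}

Write $v=v(p,q)$, $q_i=p+\omega^i(q-p)$ and $r_i=\omega^ir$, so that $B(q_i,r_i)\subseteq D$. Let $0<\kappa\le1$, and suppose that $y$ and $y'$ are joined in $B(p,2r_i/\theta)$ by a path at distance at least $\kappa r_i$ from $E$. Cover the path by a bounded number of balls of radius $\kappa r_i/2$ centred on it. Then \eqref{volume} gives
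\begin{equation}\label{chain}
d(y,y')\le A(\kappa)\,v^{1/n}.
\end{equation}
In particular, $d(q_i,q_{i+1})\le A(\omega)v^{1/n}$.

Call $i$ \emph{thin} if every point of $E\cap B(p,r_i/\theta)$ lies within $\theta r_i$ of $O(p)$. Suppose that all $i<m$ are thin. Fix $t\in[0,s]$ and let $d_i=\chi(\phi_t(q_i)/R,\phi_t(q_{i+1})/R)$. By Lemma~\ref{lem:neck}, $\min\{d_i,d_{i+2}\}\le d_{i+1}/2$ for $i<m$. So once the sequence $d_0,\dots,d_m$ fails to double at some step, it at least halves at every later step. Its sum is therefore at most four times its largest term, and
\begin{equation}\label{thin}
d(q,q_m)\le4A(\omega)\,v^{1/n}.
\end{equation}
If every index is thin, then we take $y_k=q_k$.

Otherwise, let $m\ge0$ be the first index that is not thin, and take $z\in E\cap B(p,r_m/\theta)$ with $\dist(z,O(p))>\theta r_m$. By Lemma~\ref{lem:arcs}, some point of $B(q_m,r_m/2)$ is joined to $z$ by a path in $B(p,2r_m/\theta)$ at distance at least $\delta_1r_m$ from $O(p)$, where $\delta_1>0$ is a constant. Fix $\kappa<\min\{\delta_1/2,1/4\}$ so small that Step 1 applies with $\delta=\theta\delta_1/6$. Let $q'$ be the first point of the path at distance $\kappa r_m$ from $E$, let $p'$ be a point of $E$ nearest to $q'$, and let $q''=p+\kappa(q_m-p)$.

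Both $(p',q')$ and $(p,q'')$ are contacts of radius $\kappa r_m$, and their associated balls lie in $B(p,3r_m/\theta)$. Since $\dist(p',O(p))\ge\delta_1r_m/2$, Step 1 gives $v(p',q')+v(p,q'')\le v$. Using \eqref{chain} and \eqref{thin}, we conclude that one of these two contacts, say $(p^1,q^1)$, satisfies
\[ v(p^1,q^1)\le v/2,\qquad d(q,q^1)\le A_3v^{1/n},\qquad |q^1-p^1|\le r/4. \]
Now repeat the argument with $(p^1,q^1)$. Either we reach a contact for which every index is thin, or we obtain contacts $(p^k,q^k)$ whose associated balls shrink to a point of $E$. In both cases Step 2 follows by summing the series $\sum2^{-k/n}$.

\medskip
\emph{Step 3. There is a constant $v_0>0$ such that $v(p,q)\ge v_0$ for every contact with $\max_{0\le t\le s}|\phi_t(q)|\le R$.}

Suppose that $A_2v(p,q)^{1/n}$ is less than the chordal distance from $\cB(0,1)$ to $\infty$. Then the points $\phi_t(y_k)$ from Step 2 are bounded, uniformly in $k$ and $t\in[0,s]$. The limit $y$ of $(y_k)$ therefore has a bounded orbit for $0\le t<T_+(y)\le s$, which is impossible.

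\medskip
\emph{Step 4. There is a ball $U'\subseteq U$ about $p_0$ such that $U'\setminus O(p_0)\subseteq D$.}

The set $U'\setminus O(p_0)$ is connected and meets $D$, so it is enough to find $U'$ with $U'\cap\partial D\subseteq O(p_0)$. Suppose that there is none. The points of $E$ that lie on the boundary of a ball in $D$ are dense in $\partial D$, so there are such points $z_i\in U\setminus O(p_0)$ tending to $p_0$. Each compact set $O(z_i)$ omits $p_0$. After passing to a subsequence, $z_j\notin O(z_i)$ whenever $i\ne j$.

Fix an integer $J>\vol(\RR)/v_0$. By \eqref{return} and continuity, sufficiently small balls $B_i$ about $z_1,\dots,z_J$ have pairwise disjoint sets $W(B_i)$. Choose a contact at each $z_i$ whose associated ball lies in $B_i$. Then choose $R$ so large that Step 3 applies to all $J$ contacts. We obtain $Jv_0\le\vol(\RR)$, a contradiction.

\medskip
\emph{Step 5. The extension.} By Lemma~\ref{lem:arcs}(iii), $\phi_s$ extends from $U'\cap D$ to a quasiconformal map $\psi:U'\to\RR$. As $\psi(\phi_{-t}(p_0))=\phi_{s-t}(p_0)$ for small $t>0$, we have $\psi(p_0)=\infty$. If $y\notin O(p_0)$ is near $p_0$ and $|t|$ is small, then $\phi_t(y)\in U'\setminus O(p_0)$ by \eqref{return}, and so
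\[ \psi(\phi_t(y))=\phi_{s+t}(y)=\phi_t(\psi(y)). \]
Thus, for small $|t|$, the map $\psi\circ\phi_t\circ\psi^{-1}$ agrees with $\phi_t$ almost everywhere on a fixed neighbourhood of $\infty$. Together these two maps define a quasiregular map $\Phi_t:\RR\to\RR$, which depends continuously on $t$. The group law for small times holds on a dense set, and hence everywhere. So these maps generate a one-parameter group of quasiconformal homeomorphisms. Every $\Phi_t$ agrees with $\phi_t$ on the domain of $\phi_t$, which is open and has full measure. Therefore $\Phi_t$ is $K$-quasiconformal.
\end{proof}

\section{Iteration near the identity}

We write $\tau_j$ for the escape times of a map $h_j$.

\begin{lemma}\label{lem:limit}
Let $h_j$ be uniformly $K$-quasiconformal on $B(0,R_j)$, where $R_j\to\infty$, and let $s_j\in\N$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] The $s_j$ have a common value $s$, and $|h_j(y)-y|\le\eps$ for $|y|\le1$.
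\item[(b)] We have $s_j\to\infty$, and for each $R$ there is $c_R>0$ such that $\tau_j(y,\frac12)>c_Rs_j$ for $|y|\le R$ and all large $j$.
\end{itemize}
Let $\Theta=s^{-1}\Z$ in case (a) and $\Theta=\R$ in case (b). Then there is a continuous group $(\Phi_t)_{t\in\Theta}$ of $K$-quasiconformal homeomorphisms of $\RR$ such that, along a subsequence, the following holds. If $k_j\ge0$ and $k_j/s_j\to t$, then $h_j^{k_j}\to\Phi_t$ locally uniformly on the set of $y$ with $\Phi_u(y)\ne\infty$ for all $u\in\Theta\cap[0,t]$.
\end{lemma}

\begin{proof}
In case (a), a subsequence of $h_j$ converges to a homeomorphism $g$ of $\R^n$, and we put $\Phi_t=g^{st}$.

In case (b), for $|k|\le c_Rs_j$ the maps $h_j^k$ are defined on $B(0,R-1)$ and lie within $\eps/2$ of the identity. (For negative $k$, note that $h_j^{|k|}(B(0,R))\supseteq B(0,R-1)$.) So they form a normal family with non-constant limits. If $k_j/s_j\to0$, then any limit of $h_j^{k_j}$ is a uniformly $K$-quasiconformal homeomorphism of $\R^n$ whose iterates all lie within $\eps/2$ of the identity. By Lemma~\ref{lem:newman}(i), it is the identity.

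By the Arzel\`a--Ascoli argument, a subsequence of the maps $(t,y)\mapsto h_j^{\lfloor ts_j\rfloor}(y)$ therefore converges locally uniformly near $\{0\}\times\R^n$. The limit is continuous and obeys the group law for small times. Continuing its orbits as far as possible, as for an ordinary differential equation, gives a flow $\phi$. Near each point of its domain, $\phi_t$ is a finite composition of short-time maps. Hence $h_j^{k_j}\to\phi_t$ locally uniformly there whenever $k_j/s_j\to t$. In particular $\phi$ is $K$-quasiconformal, and Theorem~\ref{thm:flow} provides $\Phi$.
\end{proof}

The choice of scale in the next proof is modelled on Zalcman's lemma \cite{Zalcman}.

\begin{proof}[Proof of Theorem~\ref{thm:times}]
Take $C$ from Lemma~\ref{lem:newman}. Call $(x',r')$ a \emph{neighbour} of $(x,r)$ if $|x'-x|\le r$ and $r/2\le r'\le2r$. Suppose that for each $j\ge10$ there is a counterexample with $\Lambda=j$. We may take $\Omega=B(x,jr)$, and we fix an integer $k^*>C\tau(x',r')$. Call $(y,\rho)$ \emph{bad} if $\rho\le\dist(y,\partial\Omega)/j$ and some neighbour satisfies
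\[ C\tau(y',\rho')<\min\{\tau(y,\rho),k^*\}. \]
Let $\eta$ be the infimum of $\rho/\dist(y,\partial\Omega)$ over the bad pairs.

If $\eta=0$ for some $j$, then we take a sequence of bad pairs for this one map along which the ratio tends to $0$. Otherwise, for each $j$ we take a bad pair $(y,\rho)$ with ratio less than $3\eta/2$. Every pair $(z,\rho/2)$ with $|z-y|\le\dist(y,\partial\Omega)/4$ then has ratio less than $\eta$, and so is not bad.

In either case, rescale the chosen pairs to $(0,1)$. We obtain maps $h_j$ on balls $B(0,R_j)$ with $R_j\to\infty$, and neighbours $(x_j,r_j)$ of $(0,1)$ such that
\[ Ct_j<\min\{\tau_j(0,1),k_j^*\},\qquad\text{where } t_j=\tau_j(x_j,r_j). \]
Put $s_j=\min\{\tau_j(0,\frac12),Ct_j\}$. If $(s_j)$ has a bounded subsequence, as it does in the first case, then hypothesis (a) of Lemma~\ref{lem:limit} holds along a subsequence. If not, then we are in the second case. Moving along a segment in steps of length at most $\frac12$ gives $\tau_j(z,\frac12)\ge C^{-2|z|-1}s_j$ for $|z|\le R_j/4$, so (b) holds.

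Let $\Phi$ be the limit group, and assume that $Ct_j/s_j\to a\in[1,\infty]$. Since $Ct_j<\tau_j(0,1)$,
\[ |\Phi_t(y)-y|\le\eps\quad\text{for }|y|\le1\text{ and }t\in\Theta\cap[0,a]. \]
Indeed, this holds for as long as the orbit of $y$ avoids $\infty$, and so prevents it from reaching $\infty$.

If $a=\infty$, then $\Phi$ is trivial by Lemma~\ref{lem:newman}(i), and $h_j^{s_j}$ tends to the identity. This is impossible, because $s_j=\tau_j(0,\frac12)$ for large $j$. If $a<\infty$, then Lemma~\ref{lem:newman}(ii) gives $|\Phi_t(y)-y|\le\eps/4$ for $|y|\le3$ and $t\in\Theta\cap[0,a/C]$. Hence $h_j^{t_j}\to\Phi_{a/C}$ uniformly on $\cB(0,3)$. This too is impossible, because $h_j^{t_j}$ moves a point of that ball by more than $\eps r_j\ge\eps/2$.
\end{proof}

Orbits starting in $\cB(x,r)$ remain in $\cB(x,2r)$ before time $\tau(x,r)$. So, when this time is finite,
\begin{equation}\label{speed}
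\eps r<\tau(x,r)\max_{|y-x|\le2r}|h(y)-y|.
\end{equation}

\begin{corollary}\label{cor:local}
Let $h$ be uniformly $K$-quasiconformal on a domain $\Omega$, and not the identity. There exist $\delta>0$ and $N$, depending only on $n$ and $K$, such that the following hold.
\begin{enumerate}
\item If $B(x,\Lambda r)\subseteq\Omega$, then $\tau(x,r)<\infty$.
\item For each $x\in\Omega$, we have $\max_{|y-x|\le r}|h(y)-y|\ge r^N$ for all small $r$.
\item The fixed set of $h$ has Hausdorff dimension at most $n-\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $\tau(x,r)=\infty$ and let $y\in\Omega$. Use Theorem~\ref{thm:times} first to shrink the radius and then to move along a path from $x$ to $y$. This gives $\tau(y,\rho)=\infty$ for all small $\rho$, so $h(y)=y$. Thus (i) holds. Repeatedly doubling the radius now gives $\tau(x,r)=O(r^{-\log_2C})$ as $r\to0$, and (ii) follows from \eqref{speed}.

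For (iii), it suffices to show that the fixed set is locally porous, with a constant depending only on $n$ and $K$. If not, then rescaling gives maps $h_j$, none the identity, on domains containing $B(0,j)$, such that every point of $B(0,1)$ is within $1/j$ of a fixed point of $h_j$. By \eqref{shell} these maps are locally bounded, so they tend to the identity on $\cB(0,1)$. Let $s_j=\tau_j(0,\frac12)$, which is finite by (i). Along a subsequence either (a) holds in Lemma~\ref{lem:limit} or, by Theorem~\ref{thm:times}, (b) does. The limit group fixes $\cB(0,1)$ pointwise, so it is trivial by Lemma~\ref{lem:newman}(i). Then $h_j^{s_j}$ tends to the identity, contrary to the choice of $s_j$.
\end{proof}

\section{Beltrami systems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If one solution is constant, then the conclusions follow from discreteness, Theorem~\ref{thm:FN} and \eqref{shell}. So we assume that neither is constant. Suppose that $h=g^{-1}\circ f$ is defined and injective on a ball, where $g^{-1}$ is a local inverse. By the chain rule, $h$ and all of its iterates solve \eqref{beltrami} with $H$ replaced by $G$. Hence $h$ is uniformly $K$-quasiconformal, with $K=\beta^{2(n-1)}$.

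\medskip
(i) The open set $\Omega_0=\Omega\setminus(B_f\cup B_g)$ is connected and dense in $\Omega$. Apply Corollary~\ref{cor:local}(iii) to $h$ on a small ball about a point of $Z\cap\Omega_0$. Either $Z$ contains the ball, or it meets the ball in a set of dimension at most $n-\delta$. So the interior of $Z\cap\Omega_0$ is closed in $\Omega_0$. It is empty because $f\ne g$, and thus $Z\cap\Omega_0$ has dimension at most $n-\delta$. Bonk and Heinonen \cite{BH} proved that the branch set of a non-constant $K$-quasiregular map has Hausdorff dimension at most $n-\delta'$, for some $\delta'(n,K)>0$. Part (i) follows after decreasing $\delta$.

\medskip
(ii) Suppose that $V\subseteq\Omega$ is a domain and that $V\setminus Z$ is the disjoint union of non-empty open sets $V_1$ and $V_2$. Let $u=f$ on $V_1$ and $u=g$ elsewhere in $V$. As $f-g$ is continuous and vanishes on $V\cap\partial V_1$, the map $u$ is continuous and in $W^1_{n,\mathrm{loc}}(V)$. Almost everywhere, its derivative is $f'$ on $V_1$ and $g'$ off $V_1$. So $u$ is a solution. It agrees with $g$ on $V_2$ but not on $V_1$, which contradicts (i).

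\medskip
(iii) We may assume that $x=0$ and $f(0)=g(0)=0$. Suppose first that $g$ is locally injective at $0$, so that $h$ is defined near $0$. If $i(0,h)=1$, then Corollary~\ref{cor:local}(ii) applies, by (i). If $i(0,h)>1$, then $\max_{|y|=r}|h(y)-y|\ge r$ for small $r$, by homotopy invariance of the degree. In either case the required bound follows, with a larger $N$, since $g^{-1}$ is locally H\"older continuous with exponent $\alpha$.

In general, suppose that $|f(y)-g(y)|=O(|y|^m)$ for every $m$. As in \cite{GMRV,FN}, we consider the rescaled maps $g_r(y)=g(ry)/L(0,g,r)$. By Theorem~\ref{thm:FN}, they are locally bounded as $r\to0$, and $L(0,g,r)\ge cr^\nu$ for some $c>0$. So every sequence $r_j\to0$ has a subsequence along which $g_{r_j}$ converges to a quasiregular map $g_\infty$ of $\R^n$, which is non-constant by the normalization.

Call $y\ne0$ \emph{$\eta$-regular} if $g$ is injective on $B(y,\eta|y|)$. If $y_j$ is $\eta$-regular and $y_j/r_j\to y\ne0$, then $y\notin B_{g_\infty}$. Conversely, if a compact set $Y$ avoids $B_{g_\infty}\cup\{0\}$, then a degree argument gives $\eta>0$ such that $r_jY$ consists of $\eta$-regular points for large $j$. Since $B_{g_\infty}$ contains no sphere, compactness provides $\eta_1>0$ and, for large $k$, $\eta_1$-regular points $y_k$ with $|y_k|=2^{-k}$. Since $B_{g_\infty}$ separates no shell, compactness then provides $\eta\in(0,\frac12)$ such that, for large $k$, the points $y_k$ and $y_{k+1}$ are joined in $\{2^{-k-2}<|y|<2^{1-k}\}$ by a path of $\eta$-regular points.

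Let $y$ be $\eta$-regular and near $0$, and let $z\in B(y,\eta|y|/2)$. The limits $g_\infty$ are open, so $L(z,g,\eta|y|/4)/L(0,g,|y|)$ is bounded below. By \eqref{shell}, there is $c'>0$ such that
\[ l(z,g,\rho)\ge c'(\rho/|y|)^{1/\alpha}|y|^\nu\quad\text{for }\rho\le\eta|y|/4. \]
Consequently $h_y=(g|_{B(y,\eta|y|)})^{-1}\circ f$ is defined on $B(y,\eta|y|/2)$, and there
\begin{equation}\label{flat}
|h_y(z)-z|=O(|y|^m)\quad\text{for every } m,
\end{equation}
uniformly in $y$ and $z$. Being quasiregular and close to the identity, $h_y$ is injective on $B(y,\eta|y|/4)$. By (i), it is not the identity there.

Put $\rho(y)=\eta|y|/(4\Lambda)$ and let $\tau(y)$ be the escape time of $\cB(y,\rho(y))$ under $h_y$. It is finite by Corollary~\ref{cor:local}(i). If $y'$ is $\eta$-regular and $|y'-y|\le\rho(y)$, then $h_{y'}=h_y$ on $\cB(y',2\rho(y'))$, by \eqref{flat} and the injectivity of $g$ on $B(y,\eta|y|)$. So Theorem~\ref{thm:times} gives $\tau(y)\le C\tau(y')$. A bounded number of such steps, between points of the above path, leads from $y_{k+1}$ to $y_k$. Hence $\tau(y_k)$ grows at most exponentially in $k$. But \eqref{speed} and \eqref{flat} show that it grows faster than every exponential. This contradiction completes the proof.
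\end{proof}

\section{Uniformly quasiregular mappings}

\begin{proof}[Proof of Theorem~\ref{thm:uqr}]
By a theorem of Iwaniec and Martin \cite{IM96}, $f$ preserves a measurable conformal structure $G$ whose bound depends only on $n$ and $K$. That is, all the iterates, including the identity $f^0$, solve \eqref{beltrami} with $H=G$. If $0\le j<k$, then $f^j\ne f^k$ because their degrees differ. We may therefore apply Theorem~\ref{thm:main} to these two maps, on the complement in $\R^n$ of their finitely many poles.

The points with finite forward orbit form the countable union of the sets $\{f^j=f^k\}$, and this gives (i). If $f|_U$ had finite order, then $U$ would be an open set of periodic points, so (ii) follows from (i). Finally, (iii) is Theorem~\ref{thm:main}(iii) with $g$ the identity.
\end{proof}

\end{document}
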